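\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mvol}{mvol}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{problem}[prop]{Problem}

\begin{document}

\title{Limits and maximal volume of real hypersurfaces on a projective manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample real line bundle on a real projective manifold. We determine all joint limits of the complex and the real zero sets of real sections of $L^k$: a closed positive current and a varifold arise in this way if and only if the varifold is dominated by the normal derivative of the potential of the current. This solves the problem of finding the asymptotics of the largest volume of a real hypersurface in $|kL|$, for any such manifold and any Riemannian metric on its real locus. On a real abelian surface with connected real locus the answer is given by the perimeter of a Voronoi cell.
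\end{abstract}

\maketitle

\section{Introduction}

In \cite{Dem82} Demailly, extending work of Lelong, described the weak limits of effective divisors on a projective manifold $X$. In the presence of an ample line bundle $L$ the result takes the following form (see also \cite{Gue99}).

\begin{thm}
The weak limits of currents $k^{-1}[D_k]$ with $D_k\in|kL|$ are exactly the closed positive currents in $c_1(L)$.
\end{thm}

Suppose now that $X$ and $L$ are defined over $\R$. Let $\sigma$ be the conjugation, let $n:=\dim X$, and assume that the real locus $M:=X(\R)$ is nonempty. We give $M$ a Riemannian metric $g$. A real effective divisor $D$ then has a second geometric object attached to it, namely its real locus.

A \emph{varifold} will mean a finite positive measure $V$ on the bundle of tangent hyperplanes of $M$, and $\|V\|$ denotes its projection to $M$. The real points of the regular part of the support of $D$ form a smooth hypersurface in $M$. Integration over its tangent hyperplanes, with the multiplicities of $D$, defines a varifold $[D_\R]$. The largest possible volume
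$$\mvol(L):=\sup\{\|[D_\R]\|(M): D\in|L|\text{ real}\}$$
was introduced on surfaces by Moncet \cite{Mon12}. It is superadditive in $L$, and by Crofton's formula $\mvol(kL)$ grows at most linearly.

\begin{problem}\label{problem}
Which pairs $(T,V)$ are limits of pairs $k^{-1}([D],[D_\R])$ with $D\in|kL|$ real? In particular, what is the limit of $\mvol(kL)/k$?
\end{problem}

On the round projective space the second question is settled by Crofton's formula, since unions of hyperplanes attain the bound. To our knowledge the limit was only known in situations of this kind, where explicit extremal divisors are at hand. In this paper we answer both questions in general.

A \emph{real chart} is a holomorphic chart $z=x+iy$ in which $\sigma(z)=\bar z$. We normalize $dd^c$ so that $dd^c\log|f|=[f=0]$. A closed positive $(1,1)$-current $T$ is \emph{real} if $\sigma^*T=-T$. In a real chart we can then write $T=dd^cu$ with $u(\bar z)=u(z)$. For $v\in\R^n$ we set
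\begin{equation}\label{beta}
\beta_v(T):=\lim_{t\downarrow0}\frac{u(x+itv)-u(x)}{\pi t}\,dx.
\end{equation}
We will see that the limit exists in the sense of distributions and is a positive measure.

When working in a chart we let varifolds refer to the Euclidean metric. This amounts to multiplying them by a fixed positive continuous function. We identify a hyperplane with its Euclidean unit normal $\pm\xi$, and define a measure $V_v$ by
$$\int\chi\,dV_v:=\int\chi(x)\,|\xi\cdot v|\,dV(x,\xi).$$
For a hypersurface this counts the intersections with the lines parallel to $v$.

\begin{definition}
We say that $V$ is \emph{dominated} by $T$ if $M$ is covered by real charts in which $V_v\le\beta_v(T)$ for all $v\in\R^n$.
\end{definition}

Our main result says that this local inequality is the only constraint.

\begin{thmA}
Let $T\in c_1(L)$ be a real closed positive current and let $V$ be a varifold on $M$. The following are equivalent.
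\begin{itemize}
\item[(i)] $(T,V)$ is a weak limit of pairs $k_j^{-1}([D_j],[D_{j,\R}])$ with $D_j\in|k_jL|$ real.
\item[(ii)] For all large $k$ there are smooth real $D_k\in|kL|$ such that $k^{-1}([D_k],[D_{k,\R}])\to(T,V)$.
\item[(iii)] $V$ is dominated by $T$.
\item[(iv)] In every real chart we have $V_v\le\beta_v(T)$ for all $v$.
\end{itemize}
\end{thmA}

\begin{corA}
The limit pairs form a convex set which depends only on $c_1(L)$. If $(T,V)$ is a limit pair and $0\le V'\le V$, then so is $(T,V')$.
\end{corA}

Thus any part of the real locus can be erased without changing the limit of the complex zeros.

To pass to volumes we need a quantity from convex geometry. For a seminorm $p$ on $T_xM$ let
$$F(p):=\sup\Big\{\sum_i|\xi_i|_g:\ \xi_1,\dots,\xi_l\in T_x^*M,\ \ \sum_i|\xi_i(v)|\le p(v)\text{ for all }v\Big\}.$$
When $n=2$ this is one quarter of the integral of $p$ over the unit circle. In a real chart put $\beta:=\sum_j\beta_{e_j}(T)$. Then $\beta_v(T)=p_x(v)\,\beta$ for a measurable field of seminorms $p_x$. If $\rho\,dx$ is the volume element of $g$ we define
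$$a(T):=F(p_x)\,\rho\,\beta .$$
For $T\in c_1(L)$ this does not depend on the chart (see Appendix \ref{app}), so $a(T)$ is a measure on $M$.

\begin{thmB}
For every open set $U\subset M$ we have
$$\lim_{k\to\infty}\frac1k\sup\big\{\|[D_\R]\|(U):D\in|kL|\text{ real}\big\}=\sup_Ta(T)(U),$$
where $T$ runs over the real closed positive currents in $c_1(L)$. The limit is the same if only smooth divisors are allowed. For $U=M$ the supremum on the right is attained, so that
$$\lim_{k\to\infty}\frac{\mvol(kL)}k=\max_Ta(T)(M).$$
\end{thmB}

For $X=\mathbb P^n$ this gives the asymptotics of the largest area that the zero set of a polynomial of degree $k$ can have in a given bounded open subset of $\R^n$.

It is enough to test envelopes. Fix a real K\"ahler form $\theta\in c_1(L)$. For $f\in C^0(M)$ let $P_Mf$ be the upper semicontinuous regularization of the supremum of all $\theta$-psh functions that are at most $f$ on $M$.

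\begin{thmC}
We have $\displaystyle\lim_{k\to\infty}\frac{\mvol(kL)}k=\sup_{f\in C^0(M)}a(\theta+dd^cP_Mf)(M)$.
\end{thmC}

In some cases the maximum can be found explicitly. Let $X=\C^n/\Lambda$, where $\Lambda$ is stable under conjugation. Then $\Gamma:=\operatorname{Im}\Lambda$ is a lattice in $\R^n$, and $c_1(L)$ contains $dd^cQ(y)$ for a unique positive definite quadratic form $Q$. Consider the Voronoi cell
$$\mathcal V:=\{\xi\in\R^n:\xi\cdot\gamma\le Q(\gamma)\text{ for all }\gamma\in\Gamma\},$$
and let $h_{\mathcal V}$ be its support function.

\begin{thmD}
Assume that $M$ is connected, and give it the flat metric induced by $\R^n$. Then
$$\lim_{k\to\infty}\frac{\mvol(kL)}k=\frac1\pi\vol(M)F(h_{\mathcal V}).$$
When $n=2$ this equals $\frac1{4\pi}\operatorname{area}(M)\operatorname{perimeter}(\mathcal V)$.
\end{thmD}

The difficult part of Theorem A is to produce divisors with the prescribed real zeros. We first do this for continuous potentials.

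\begin{prop}\label{key}
If $T\in c_1(L)$ is a real closed positive current with continuous potentials and $V$ is dominated by $T$, then \textup{(ii)} holds.
\end{prop}

A general current cannot be reduced to this case by the usual regularization, because $\beta_v$ vanishes for smooth forms. We instead average in the real directions only (Section \ref{secreg}). Logarithmic poles along divisors are truncated at many levels, and at each level the zeros are moved to the real locus (Section \ref{secA}). Theorems B, C and D are derived in Appendix \ref{app}.

\subsection{Related work}

Moncet \cite{Mon12} compared $\mvol$ with the complex volume as the class varies over the ample cone of a surface. His estimates hold up to multiplicative constants, and he related them to the entropy of automorphisms. Lower bounds of order $k$ follow from the min-max estimates of Gromov and Guth (see \cite{Gut09}). Upper bounds of Crofton type for trigonometric polynomials on two-tori are used by Sun \cite{Sun26}. For a random section in the usual Gaussian model the expected real volume is only of order $\sqrt k$ \cite{Let16}.

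Bounding real zeros on lines by complex growth is a classical device, used for nodal sets by Donnelly-Fefferman \cite{DF88}. For the extremal function of a compact subset of $\R^n$ the derivative \eqref{beta} appears in the work of Bedford-Taylor \cite{BT86} and in Baran's Bernstein inequality \cite{Bar92}. The measures $V_v$ describe a field of zonoids. Such fields are attached to random submanifolds by Mathis-Stecconi \cite{MS24}.

Gayet-Welschinger \cite{GW14} used H\"ormander's estimates to implant local models in real sections at the scale $k^{-1/2}$. Ancona \cite{Anc22} constructed real hypersurfaces with of the order of $k^n$ prescribed components. The gluing of local convolutions in Section \ref{secreg} adapts an argument of B\l ocki-Ko\l odziej \cite{BK07}, and the use of many scales in Section \ref{secA} is in the spirit of Viro's patchworking.

\section{Preliminaries}

\subsection{Real $\theta$-psh functions}

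Let $h$ be a conjugation invariant metric on $L$ with curvature $\theta$. A function is called real if it is $\sigma$-invariant, and a section is called real if it is equivariant. The real closed positive currents in $c_1(L)$ are the currents $\theta+dd^c\vp$ with $\vp$ real and $\theta$-psh. We use the words ``pair'' and ``dominated'', and the symbol $\beta_v$, for potentials as well as for currents.

In a real chart we trivialize $L$ by a real frame of norm $e^{-\phi}$, so that $u=\vp+\phi$ is psh. We write $u^*(z,r)$ for the supremum of $u$ on the ball $B(z,r)\subset\C^n$. It is continuous in $(z,r)$ and convex in $\log r$, and its slope tends to the Lelong number $\nu(u,z)$ as $r\to0$.

We will use the following standard results, for which we refer to \cite{Dem12,DemB}.

\smallskip\noindent\emph{Richberg's theorem.} Let $\vp$ be continuous and strictly $\theta$-psh, and let $\Omega\subset X$ be open. Then $\vp$ is a uniform limit of continuous strictly $\theta$-psh functions that are smooth on $\Omega$ and equal to $\vp$ off $\Omega$. If $\vp$ and $\Omega$ are $\sigma$-invariant, averaging makes these functions real.

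\smallskip\noindent\emph{Siu's theorem.} The sets $\{\nu(T,\cdot)\ge c\}$, $c>0$, are analytic. If $T$ has generic Lelong number $\lambda$ along a prime divisor $D$, then $T-\lambda[D]\ge0$.

\smallskip\noindent\emph{Multiplier ideals.} Let $\mathcal I(d\vp)$ be the sheaf of germs $f$ such that $|f|^2e^{-2d\vp}$ is integrable. There is a $d_0$ such that $L^{d+d_0}\otimes\mathcal I(d\vp)$ is globally generated for all $d\ge1$. If the $f_i$ are local generators, then $d\vp\le\log\max|f_i|+O(1)$ by the Ohsawa-Takegoshi theorem.

\begin{lem}\label{horm}
Let $\psi$ be smooth, real and strictly $\theta$-psh. Let $\tilde s_k$ be smooth real sections of $L^k$ with $|\bar\partial\tilde s_k|e^{-k\psi}\le Ce^{-2\delta k}$, where $\delta>0$. Then for large $k$ there are real holomorphic sections $s_k$ with $|s_k-\tilde s_k|e^{-k\psi}\le e^{-\delta k}$ on $X$.
\end{lem}

\begin{proof}
Solve $\bar\partial e_k=\bar\partial\tilde s_k$ with H\"ormander's $L^2$ estimate for the metric $h^ke^{-2k\psi}$, and average to make $e_k$ real. The interior estimate for $\bar\partial$ on balls of radius $1/k$ turns the $L^2$ bound into a uniform bound, at the cost of a power of $k$. Put $s_k:=\tilde s_k-e_k$.
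\end{proof}

\subsection{The measures $\beta_v$}

\begin{lem}\label{slice}
If $u\le0$ is psh on $B(0,4)$, then for $|y|\le1$ we have
$$\int_{|x|\le2}|u(x+iy)|\,dx\le C_n|u^*(0,1)|.$$
\end{lem}

\begin{proof}
By the compactness theorem for psh functions, the $L^1$ norm of $u$ on a compact set is at most $C|u^*(0,1)|$. Consider the upper half of the disc $\{|z|<2r\}\subset\C$. Its harmonic measure at any point $w$ with $|w-ir|<r/2$ is at least $c\,dx$ on $[-r,r]$. Hence a nonpositive subharmonic function satisfies $c\int_{-r}^r|u|\,dx\le|u(w)|$. We apply this in each variable in turn, integrate over $w$, and cover the slice by finitely many small cubes.
\end{proof}

Let $u$ be psh, let $\chi\ge0$ be a test function on $\R^n$, and put
$$H(y):=\int u(x+iy)\chi(x)\,dx .$$
When $u$ is smooth we have $\partial_{iv}^2u\ge-\partial_v^2u$, and so $\partial_v^2H(y)\ge-\int u(x+iy)\,\partial_v^2\chi\,dx$. By Lemma \ref{slice} and decreasing approximation, $H+C|y|^2$ is convex near $0$ for any psh $u$. The constant is uniform when $u$ stays in an $L^1_{loc}$-compact family of psh functions.

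If $u$ is real then $H$ is even, so its one-sided derivative at $0$ is a seminorm in the direction $v$. It follows that the limit \eqref{beta} exists and is a positive measure, that $\beta_v$ is a seminorm in $v$ and additive in $u$, and that
\begin{equation}\label{cone}
H(y)\ge H(0)+\pi\int\chi\,d\beta_y(u)-C|y|^2.
\end{equation}
Adding a smooth real function to $u$ does not change $\beta_v$. Applying \eqref{cone} and Lemma \ref{slice} to $u(x+rz)-u^*(x,4r)$ gives
\begin{equation}\label{density}
\beta_v(u)\big(B(x,r)\cap\R^n\big)\le C|v|\,r^{n-1}\big(u^*(x,4r)-u^*(x,r)\big).
\end{equation}

\begin{lem}\label{lines}
Write $x=(x_1,x')$, and let $\mu_{x'}$ be the Riesz measure of $u(\cdot,x')$. Then
$$\int\chi\,d\beta_{e_1}(u)=\int_{\R^{n-1}}\int_\R\chi(x_1,x')\,d\mu_{x'}(x_1)\,dx'.$$
Consequently $\beta_v([D])=[D_\R]_v$ for every real effective divisor $D$ and every $v$.
\end{lem}

\begin{proof}
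For almost every $x'$, Green's formula shows that $\int\chi\cdot(1-|y_1|/t)_+\,d\mu_{x'}$ equals
$$\int\chi\,\frac{u(x_1+it,x')-u(x_1,x')}{\pi t}\,dx_1+\frac1{2\pi}\iint u\,\partial_1^2\chi\cdot(1-|y_1|/t)_+\,dx_1dy_1.$$
After integration over $x'$ the last term is $O(t)$ by Lemma \ref{slice}. Letting $t\downarrow0$ gives the formula.

For $u=\log|f|$ the inner integral counts the real zeros of $f(\cdot,x')$. Almost every line misses the singular points of the support of $D$ and, by Sard's theorem, meets the rest of the real locus transversally. The area formula now gives $\beta_{e_1}([D])=[D_\R]_{e_1}$. Other directions follow by rotation.
\end{proof}

\begin{lem}\label{nec}
In Theorem A, \textup{(i)} implies \textup{(iv)}. The varifolds $k^{-1}[D_\R]$ with $D\in|kL|$ real have uniformly bounded mass.
\end{lem}

\begin{proof}
We can choose real local potentials $u_j$ of $k_j^{-1}[D_j]$ that converge in $L^1_{loc}$ to a potential $u$ of $T$. The corresponding functions $H_j$ are uniformly semiconvex and converge to $H$ in $L^1$, hence pointwise. Lemma \ref{lines} and \eqref{cone} give
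$$\pi t\int\chi\,dV_v\le H(tv)-H(0)+Ct^2|v|^2.$$
Divide by $t$ and let $t\downarrow0$. The mass bound also follows from \eqref{cone}, since $\|V\|\le\sum_jV_{e_j}$ for any varifold.
\end{proof}

\begin{lem}\label{analytic}
Let $V$ be dominated by $T$, and let $Z\subset X$ be a proper analytic subset. Then the part of $V$ that lies over $Z$ has the form $\sum_ia_i[D_{i,\R}]$. Here the $D_i\subset Z$ are $\sigma$-invariant prime divisors, and $a_i$ is a function with values in $[0,\lambda_i]$, where $\lambda_i$ is the generic Lelong number of $T$ along $D_i$.
\end{lem}

\begin{proof}
Write $T=\sum\lambda_i[D_i]+T'$, the sum being over the $\sigma$-invariant prime divisors in $Z$. The set $Z\cap M$ has finite $\mathcal H^{n-1}$-measure. Its points with $\nu(T',x)>0$ lie in countably many analytic sets of codimension at least two, so they form an $\mathcal H^{n-1}$-null set. By \eqref{density} the upper $(n-1)$-density of $\beta_v(T')$ at $x$ is at most $C|v|\nu(T',x)$. The density theorem \cite[Thm. 3.2]{Sim83} shows that $\beta_v(T')$ puts no mass on $Z$.

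Over $Z$ we therefore have $V_v\le\sum\lambda_i[D_{i,\R}]_v$. Disintegrate $V$ with respect to $\mathcal H^{n-1}$. At almost every $x\in D_i\cap M$ the fibre measure $m_x$ satisfies $\int|\xi\cdot v|\,dm_x\le\lambda_i|\xi_x\cdot v|$ for all $v$, where $\xi_x$ is the normal of $D_i$. Taking $v\perp\xi_x$ shows that $m_x$ is a point mass at $\xi_x$, and taking $v=\xi_x$ bounds its weight.
\end{proof}

\subsection{Local modifications along $M$}

Choose a real embedding $X\subset\mathbb P^N$, and set
$$\kappa([z]):=\frac12\log\Big(1+\frac{|z\wedge\bar z|}{|z|^2}\Big).$$
Since $(|z|^2+|z\wedge\bar z|)^{1/2}$ is a complex norm, namely the Lie norm, $\kappa$ is quasi-psh. It is continuous, real and nonnegative, and it vanishes on $M$. In a real chart we locally have $\kappa\ge c|y|$ with $c>0$. Adding a small multiple of $\kappa$ to a potential will give us the room needed in the next lemma.

Fix $\eta>0$ and $0<\gamma<1/2$. To a closed ball $B=\{|x-x_0|\le r\}\subset\R^n$ we associate
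$$B':=\{|x-x_0|^2\le(1-2\gamma)r^2\},\qquad \hat B:=\{x+iy:x\in B,\ |y|\le r\},$$
and the real polynomial
$$b_B(z):=\frac\eta r\Big((1-\gamma)r^2-\sum_j(z_j-x_{0,j})^2\Big).$$

\begin{lem}\label{bump}
Let $u$ and $w_0$ be continuous on $\hat B$, and let $0\le e<\eta\gamma r$. Assume that $w_0\le u-3\eta|y|+e$ on $\hat B$ and that $w_0\ge u-e$ on $B$. Then $w:=w_0+\operatorname{Re}b_B$ satisfies $w<u$ on $\partial\hat B$, $w>u$ on $B'$, and $w\le u+\eta r$ on $\hat B$.
\end{lem}

\begin{proof}
On $\hat B$ we have $w-u\le\frac\eta r\big((1-\gamma)r^2-|x-x_0|^2\big)-2\eta|y|+e$. On $B'$ we have $w-u\ge\eta\gamma r-e$.
\end{proof}

\section{Regularization in the real directions}\label{secreg}

In this section $\theta$ may be any real K\"ahler form on $X$.

\begin{definition}
A pair $(\vp,V)$ is \emph{regular} if $\vp$ is continuous, real and strictly $\theta$-psh, and $V$ lies over finitely many disjoint compact sets, each contained in a real chart in which the following holds. We have $V=m_x\,dx$, where the measure $m_x$ is continuous in $x$ in total variation. Near the compact set $\vp|_M$ is smooth, and
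\begin{equation}\label{regular}
\vp(x+iy)\ge\vp(x)+\pi\int|\xi\cdot y|\,dm_x(\xi)-C|y|^2.
\end{equation}
\end{definition}

In a regular pair $V$ is clearly dominated by $\vp$.

\begin{lem}\label{reg}
Let $\vp$ be real and $\theta$-psh, and let $V$ be dominated by $\vp$. Assume that $\nu(\vp,x)=0$ for $\|V\|$-almost every $x$. Then $(\vp,V)$ is a limit of regular pairs. Their varifolds can be taken to lie over any given neighbourhood of the support of $\|V\|$.
\end{lem}

\begin{proof}
We may assume that $\vp\le0$. Cover $X$ by finitely many open sets $U_j$, each relatively compact in a chart where $\theta=dd^c\phi_j$. We ask that either $U_j$ is $\sigma$-invariant and the chart is a real chart in which domination holds, or $\overline U_j$ misses $M$.

Choose smooth functions $b_j$ on $\overline U_j$, real in the first case, such that $|b_j|\le2$, $b_j\le-1$ near $\partial U_j$, and $\max_jb_j\ge0$ on $X$. By adding small generic constants we can also arrange that the sets $\{b_i=b_j\}$, $i\ne j$, are $\|V\|$-null.

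Let $\varrho$ be a smooth even probability density supported in the unit ball of $\R^n$. On $U_j$ put
$$\vp_{j,\tau}(z):=\int_{\R^n}\vp(z+\tau t)\varrho(t)\,dt .$$
By Section 2.2 this function is smooth in $x$ and semiconvex in $y$, with locally uniform bounds, so it is continuous. It is $(1+C\tau)\theta$-psh.

Let $S_\tau(z)$ be the supremum of $\vp$ on the geodesic ball of radius $\tau$ about $z$, and put $\ell:=|\log\tau|$. We claim that for small $\tau$
\begin{equation}\label{compare}
|\vp_{j,\tau}-S_\tau|\le C_0\,\frac{1+|S_\tau|}{\ell}\quad\text{on }U_j,
\end{equation}
where $C_0$ depends only on the charts. Let $u:=\vp+\phi_j$, and let $A\ge4$ be a bi-Lipschitz constant for the chart. Up to an error $O(\tau)$, the number $S_\tau(z)+\phi_j(z)$ lies between $u^*(z,\tau/A)$ and $u^*(z,A\tau)$. Let $\Delta$ be the difference of these two values. By Lemma \ref{slice}, rescaled, $\vp_{j,\tau}(z)+\phi_j(z)$ is within $C\Delta+O(\tau)$ of $u^*(z,A\tau)$. Finally, for a fixed small $r_0$, convexity gives
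$$\Delta\le2\log A\;\frac{u^*(z,r_0)-u^*(z,A\tau)}{\log(r_0/A\tau)}\le C\,\frac{1+|S_\tau(z)|}\ell.$$
This proves \eqref{compare}.

Fix a small $\e>0$. Choose disjoint compact subsets $K_j\subset U_j$ of the support of $\|V\|$ that carry all but $\e$ of its mass, and such that on $K_j$ the Lelong numbers of $\vp$ vanish and $b_j$ is strictly larger than the other $b_i$. Take $0<\delta<1$ so that $b_j\ge b_i+\delta$ near $K_j$ for $i\neq j$. Then take $c>0$ with $4C_0c<\e\delta$, and define
$$\psi:=\max\Big(-c\ell,\ \max_{j:\,z\in U_j}(\vp_{j,\tau}+\e b_j)\Big).$$

Let $\tau$ be small, and suppose that at the point $z$ one of the terms $\vp_{j,\tau}+\e b_j$ is at least $-c\ell$. Then \eqref{compare} gives $1+|S_\tau(z)|\le2c\ell$. Using \eqref{compare} again, any two of the values $\vp_{i,\tau}(z)$ differ by at most $4C_0c<\e\delta$. Hence the $j$-th term never realizes the maximum near $\partial U_j$. It follows that $\psi$ is continuous and $(1+C_1\e)\theta$-psh, with $C_1$ independent of $\e$. It is real near $M$, and we make it real everywhere by replacing it with $\max(\psi,\psi\circ\sigma)$. For small $\tau$ its $L^1$ distance to $\vp$ is $O(\e)$.

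At each point of $K_j$ there is an $r$ such that $u^*(z,2r)-u^*(z,r)<\frac c2\log2$, and this persists at nearby points. By convexity and compactness, $S_\tau\ge-c\ell/2-C$ on a neighbourhood of $K_j$ in $X$ that does not depend on $\tau$. For small $\tau$ we thus have $\psi=\vp_{j,\tau}+\e b_j$ on a fixed neighbourhood of $K_j$.

Let $\varrho_\tau(x):=\tau^{-n}\varrho(x/\tau)$, and let $m_x\,dx$ be the convolution of $\mathbf 1_{K_j}V$ with $\varrho_\tau$ in the variable $x$. By domination,
$$\int|\xi\cdot y|\,dm_x(\xi)\le\int\varrho_\tau(t-x)\,d\beta_y(\vp)(t).$$
So \eqref{cone}, applied with $\chi=\varrho_\tau(\cdot-x)$, gives \eqref{regular} for $\psi$ near $K_j$. Let $V_\tau$ be the sum over $j$ of these convolutions. Then $(1-2C_1\e)(\psi,V_\tau)$ is a regular pair. It approaches $(\vp,V)$ when first $\tau\to0$ and then $\e\to0$.
\end{proof}

\section{Proof of Proposition \ref{key}}

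\begin{proof}
The pairs that satisfy (ii) form a closed set. By Lemma \ref{reg} we can therefore assume that $(\vp,V)$ is regular. We must show that any neighbourhood of this pair contains, for every large $k$, a pair coming from a smooth real divisor in $|kL|$.

We add a small multiple of $\kappa$ to $\vp$. The local weights $u=\vp+\phi$ then satisfy \eqref{regular} with an extra term $4\eta|y|$ on the right, for some $\eta>0$.

\smallskip\noindent\emph{Step 1: local models.}
Let $\gamma>0$ be small. By Vitali's theorem we can cover $\{x:m_x\ne0\}$, up to a set of measure $\gamma$, by finitely many disjoint closed balls $B$ contained in it. The radii can be taken as small as we like, and then the sets $\hat B$ are disjoint too.

Let $B$ have centre $x_0$ and radius $r\le\gamma$. Moving the mass of $m_{x_0}$ a distance at most $\gamma$, we get a measure $m_B=\sum_ic_i\delta_{\xi_i}$ with finitely many distinct directions $\pm\xi_i$ and with $c_i>0$. Put
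$$q(y):=\sum_ic_i|\xi_i\cdot y|,\qquad V':=\sum_B\mathbf 1_{B'}\,m_B\,dx .$$
Then $V'\to V$ as $\gamma\to0$. If $\gamma$ is small, then $\pi q(y)\le\pi\int|\xi\cdot y|\,dm_x+\eta|y|$ for $x\in B$.

Let $A$ be the first order Taylor polynomial of $u|_{\R^n}$ at $x_0$. Lemma \ref{bump} applies to $w_0:=A(x)+\pi q(y)$ with $e=Cr^2$, provided that $r<\eta\gamma/C$. We obtain a psh function
$$w=\operatorname{Re}(A+b_B)+\pi q(y)$$
with $w<u$ on $\partial\hat B$ and $w>u$ on $B'$.

By Richberg's theorem there is a smooth real strictly $\theta$-psh function $\psi$, with $|\psi-\vp|\le\gamma$, such that these strict inequalities also hold for $\psi+\phi$. Let $\hat\psi$ be equal to $\max(\psi,w-\phi)$ on each $\hat B$ and to $\psi$ elsewhere. It is continuous, real and $\theta$-psh, and $|\hat\psi-\vp|\le C\gamma$. Since $\psi$ is smooth, we read off from \eqref{beta} that
\begin{equation}\label{upper}
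\beta_v(\hat\psi)\le q(v)\,dx\ \text{ on each }B,\qquad\beta_v(\hat\psi)=0\ \text{ off the balls}.
\end{equation}

\smallskip\noindent\emph{Step 2: sections.}
On $\hat B$ consider the real holomorphic function
$$f_k(z):=e^{k(A+b_B)(z)}\prod_i\cos(\pi kc_i\,\xi_i\cdot z).$$
We have $|f_k|\le e^{kw}$, and $k^{-1}\log|f_k|\to w$ at every point where all $\xi_i\cdot y$ are nonzero. Multiply $f_k$ by a real cut-off function, compactly supported in the interior of $\hat B$ and equal to $1$ near $\{w\ge\psi+\phi\}$. Summing over $B$ we get a smooth real section $\tilde s_k$ of $L^k$ to which Lemma \ref{horm} applies. Let $s_k'$ be the resulting holomorphic section.

We also need sections that realize $\psi$. At a point outside $M$ let $R$ be the Levi polynomial of $\psi+\phi$. Thus $\operatorname{Re}R\le\psi+\phi-c|z|^2$ in centred coordinates, with equality at the centre. Cut off $e^{kR}$ near the point and add its conjugate. We can do this at finitely many points at once and apply Lemma \ref{horm}. A diagonal argument yields a countable dense set $\Sigma\subset X$ and real holomorphic sections $t_k$ with $|t_k|\le2e^{k\psi}$ on $X$, such that $|t_k|\ge\frac12e^{k\psi}$ at each point of $\Sigma$ for large $k$.

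Put $s_k:=s_k'+t_k$. By Bertini's theorem a real perturbation of size at most $e^{-k}e^{k\psi}$ makes its divisor $D_k$ smooth.

We have $k^{-1}\log|s_k|\le\hat\psi+o(1)$ uniformly. Moreover $k^{-1}\log|s_k|\to\hat\psi$ at the points of $\Sigma$ outside the sets $\{w\ge\psi+\phi\}$, and at almost every point where $w>\psi+\phi$. These points are dense. Indeed $w$ is pluriharmonic on a dense open set while $\psi+\phi$ is strictly psh, so $\{w=\psi+\phi\}$ has empty interior. Any $L^1$ limit of $k^{-1}\log|s_k|$ is thus at most $\hat\psi$, and at least $\hat\psi$ on a dense set. Being upper semicontinuous, it equals $\hat\psi$. Hence
$$k^{-1}[D_k]\to\theta+dd^c\hat\psi .$$

\smallskip\noindent\emph{Step 3: real zeros.}
Let $W$ be any limit point of the bounded sequence $k^{-1}[D_{k,\R}]$. Near $B'$ we have $w>\psi+\phi$. So there is a $\delta>0$ such that, for $x$ near $B'$ and $|y|\le1/k$,
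$$s_k\,e^{-k(A+b_B)}=\prod_i\cos(\pi kc_i\,\xi_i\cdot z)+O(e^{-\delta k}).$$
By Cauchy's estimates the error is exponentially small in $C^1$ on the real points.

The $i$-th factor vanishes on parallel hyperplanes with normal $\xi_i$ and spacing $1/(kc_i)$. Fix $\vartheta>0$, and remove from these hyperplanes the points within distance $\vartheta/k$ of the zeros of the other factors. This removes a fraction $O(\vartheta)$ of their area in $B'$. On what remains, the gradient of the product is at least $c(\vartheta)k$. By the implicit function theorem the zero set of $s_k$ contains graphs over the remaining pieces, with exponentially small heights and slopes. Letting $\vartheta\to0$ we get $W\ge V'$.

On the other hand, Lemma \ref{nec} and \eqref{upper} show that $W$ lies over the balls and that $W_v\le q(v)\,dx$ on $B$. Since $V'_v=q(v)\,dx$ on $B'$, the positive measure $W-V'$ has mass at most
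$$C\sum_B\sum_jq(e_j)\vol(B\setminus B')=O(\gamma).$$
Thus if $\gamma$ is small, $k^{-1}([D_k],[D_{k,\R}])$ lies in the given neighbourhood for all large $k$.
\end{proof}

\section{Proof of Theorem A}\label{secA}

Lemma \ref{reg} does not see real zeros carried by a divisor along which $T$ has a positive Lelong number. The next lemma deals with these.

\begin{lem}\label{div}
Let $\vp$ be real and $\theta$-psh with $e^\vp$ continuous, and let $V=V^0+\sum_ia_i[D_{i,\R}]$ be a finite sum, where the $D_i$ are distinct $\sigma$-invariant prime divisors. Assume that $V^0$ is dominated by $\vp$ and lies over a compact subset of $\{\vp>-\infty\}$. Assume also that outside a proper analytic subset of $D_i$ we can locally write $D_i=\{z_1=0\}$ and
$$\vp=\lambda_i\log|z_1|+\text{a smooth function},$$
where $\lambda_i>0$ and $0\le a_i\le\lambda_i$. Then $(\vp,V)$ is a limit of dominated pairs with continuous potentials.
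\end{lem}

\begin{proof}
After multiplying $\vp$ and $V$ by $1-\e$ we can assume that $\vp$ is $(1-\e)\theta$-psh. Fix a small $\e'>0$ such that $\e'\kappa$ is $\e\theta$-psh. For $J\ge1$ the function
$$\psi:=\e'\kappa+\frac1J\sum_{l=1}^J\max(\vp,-J-l)$$
is continuous, real and $\theta$-psh. When $J$ is large it equals $\vp+\e'\kappa$ near the support of $\|V^0\|$, so it dominates $V^0$.

By approximation we can assume that the functions $a_i$ are supported in finitely many disjoint compact sets, on each of which they are constant. We can also assume that each of these sets lies in a real chart as in the statement. Choose $\eta>0$ with $\e'\kappa\ge3\eta|y|$ near these sets, and let $\gamma$ be small. By Vitali's theorem we approximate each set, in $\mathcal H^{n-1}$-measure, by the trace on $\{x_1=0\}$ of finitely many small disjoint balls $B$ centred on this hyperplane.

Consider one such ball, with radius $r$, and drop the index $i$. Write $\vp+\phi=\lambda\log|z_1|+\phi'$. Let $A$ and $A'$ be the first order Taylor polynomials of $\phi$ and $\phi'$ at the centre. They depend only on $x$, and we extend them holomorphically. Put
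$$\zeta_l:=z_1\exp\Big(\frac{A'(z)-A(z)+J+l}\lambda\Big).$$
On $\hat B$ we then have, uniformly in $J$,
\begin{equation}\label{layers}
\psi+\phi=\e'\kappa+\frac1J\sum_{l=1}^J\big(A(x)-J-l+\lambda\log^+|\zeta_l|\big)+O(r^2).
\end{equation}

The Riesz measure of $\log^+|\zeta|$ lies on the unit circle. We move it to the real axis by using the Green function of $[-2,2]$,
$$G(\zeta):=\int_{-2}^2\log|\zeta-s|\,\frac{ds}{\pi\sqrt{4-s^2}}.$$
This interval has capacity one, so $\big|G(\zeta)-\log^+|\zeta|\big|\le C\min(|\zeta|,|\zeta|^{-1})$. The $\zeta_l$ form a geometric progression with ratio $e^{1/\lambda}$, and hence
\begin{equation}\label{sum}
\sum_l\big|G(\zeta_l)-\log^+|\zeta_l|\big|\le C,
\end{equation}
with $C$ independent of $J$ and $z$.

Let $J':=\lfloor Ja/\lambda\rfloor$. Define $w_0$ to be the average over $l$ in \eqref{layers}, with $\log^+|\zeta_l|$ replaced by $G(\zeta_l)$ for $l\le J'$. It is continuous, real and psh. By \eqref{layers} and \eqref{sum}, Lemma \ref{bump} applies with $u=\psi+\phi$ and $e=Cr^2+C/J$, if we first take $r$ small and then $J$ large. Let $w$ be the resulting function. Put $\hat\psi:=\max(\psi,w-\phi)$ on each $\hat B$, and $\hat\psi:=\psi$ elsewhere. Then $\hat\psi$ is continuous, real, $\theta$-psh and close to $\vp$ in $L^1$. It still dominates $V^0$, because small sets $\hat B$ miss its support.

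Near $B'$ we have $\hat\psi+\phi=w$. By Lemma \ref{lines}, $\hat\psi$ therefore dominates there the varifold
$$\frac\lambda J\sum_{l\le J'}\int_{-2}^2\mathbf 1_{B'}\,[\{\zeta_l=s\}_\R]\,\frac{ds}{\pi\sqrt{4-s^2}}.$$
As $J\to\infty$ the hypersurfaces $\{\zeta_l=s\}$ converge in $C^1$ to $\{x_1=0\}$, uniformly in $l$ and $s$. So this varifold converges to $a\mathbf 1_{B'}[D_\R]$. It remains to sum over the balls and let $\gamma,\e',\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Clearly (ii) implies (i) and (iv) implies (iii). By Lemma \ref{nec}, (i) implies (iv). Assume (iii), and write $T=\theta+dd^c\vp$. By Proposition \ref{key} it is enough to approximate $(T,V)$ by pairs as in Lemma \ref{div}.

By Siu's theorem and Lemma \ref{analytic} we can write
$$V=V^0+\sum_ia_i[D_{i,\R}],\qquad0\le a_i\le\lambda_i,$$
where the sum is countable and $\lambda_i$ is the generic Lelong number of $T$ along $D_i$. The measure $\|V^0\|$ puts no mass on proper analytic sets, and in particular none on $\{\nu(T,\cdot)>0\}$.

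Let $d$ be large, and put $d':=d+d_0+1$. The ideal $\mathcal I(d\vp)$ is defined over $\R$, and it vanishes to order at least $\lfloor d\lambda_i\rfloor$ along $D_i$. Let $\mu:\tilde X\to X$ be a projective log resolution of it over $\R$, which is an isomorphism outside its zero set. Write $\mathcal I(d\vp)\mathcal O_{\tilde X}=\mathcal O(-E)$. Then $d\,\mu^*T-[E]\ge0$, and $(d+d_0)\mu^*L-E$ is base point free. Choose a real effective exceptional $\mathbb Q$-divisor $E'$ such that $\mu^*L-E'$ is ample, and a real K\"ahler form $\tilde\omega$ in this class. Then
$$R:=d\,\mu^*T-[E]+d_0\mu^*\theta+\tilde\omega$$
is a real closed positive current in the K\"ahler class of $d'\mu^*L-E-E'$.

Take a compact set $K\subset M$ that misses the zero set of $\mathcal I(d\vp)$ and carries all but $1/d$ of the mass of $V^0$. Near $K$ the map $\mu$ is an isomorphism and $R-d\,\mu^*T$ is smooth. Thus Lemma \ref{reg} applies on $\tilde X$ to the pair $(R,d\,\mathbf 1_KV^0)$. Let $(R',V')$ be a regular pair close to it, with $V'$ supported near $K$. By Richberg's theorem we can assume that $R'$ is smooth near $E\cup E'$. Consider on $X$ the pair
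$$T_d:=\frac1{d'}\mu_*\big(R'+[E]+[E']\big),\qquad V_d:=\frac1{d'}\Big(V'+\sum_i\min(da_i,\lfloor d\lambda_i\rfloor)\,[D_{i,\R}]\Big).$$

The current $T_d$ lies in $c_1(L)$. The exponential of its potential is continuous on $\tilde X$, hence also on $X$. Only the finitely many $D_i$ with $d\lambda_i\ge1$ occur in $V_d$. Near a general point of such a divisor, $d'T_d$ is the sum of a smooth form and a multiple of $[D_i]$ that is at least $\lfloor d\lambda_i\rfloor$. So $(T_d,V_d)$ satisfies the assumptions of Lemma \ref{div}.

Finally we have $\mu_*(R+[E]+[E'])=d\,T+d_0\theta+\mu_*\tilde\omega$, and the mass of the last term does not depend on $d$. If $(R',V')$ is chosen close enough for each $d$, we conclude that $(T_d,V_d)\to(T,V)$.
\end{proof}

Corollary A follows from (iv), since $\beta_v$ is additive in $T$.

\appendix

\section{Remarks on the maximal volume}\label{app}

We first note that $F(p)$ is the maximum of $\int|\xi|_g\,dm$ over all positive measures $m$ on the unit normals with $\int|\xi\cdot v|\,dm\le p(v)$ for all $v$. Indeed these measures form a compact set. Given one of them, we cut a hemisphere into small pieces $S_i$ and use the covectors $\int_{S_i}\xi\,dm$ in the definition of $F$. In dimension two every seminorm has the form $\int|\xi\cdot v|\,dm$, and $\int_0^{2\pi}|\cos t|\,dt=4$. This gives the formula for $F$ stated in the introduction.

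\begin{lem}\label{aT}
For a real closed positive current $T\in c_1(L)$ the measure $a(T)$ is independent of the chart. It is the largest measure $\|V\|$ with $V$ dominated by $T$.
\end{lem}

\begin{proof}
In a fixed chart, the varifolds with $V_v\le\beta_v(T)$ for all $v$ are those of the form $m_x\,\beta$ with $\int|\xi\cdot v|\,dm_x\le p_x(v)$ almost everywhere. With respect to $g$ such a varifold has weight $\big(\int|\xi|_g\,dm_x\big)\rho\,\beta\le a(T)$. A measurable selection of maximizers $m_x$ gives equality. The restriction of this varifold to a compact part of the chart is dominated by $T$. By Theorem A it satisfies the inequalities in every other chart as well, and this proves the independence. A global maximizer is obtained by partitioning $M$ into Borel sets contained in charts.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{lines}, $k^{-1}[D_\R]$ is dominated by $k^{-1}[D]$. Lemma \ref{aT} then gives the upper bound for each $k$. Conversely, given $T$, choose a dominated $V$ with $\|V\|=a(T)$, and take smooth divisors $D_k$ as in Theorem A. Since $U$ is open,
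$$\liminf_{k\to\infty}k^{-1}\|[D_{k,\R}]\|(U)\ge a(T)(U).$$
By (i) and Lemma \ref{nec} the dominated pairs form a compact set. The function $\|V\|(M)$ is continuous on it, so the maximum is attained.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma \ref{slice} we have $\sup_X\psi\le\sup_M\psi+C$ for all $\theta$-psh $\psi$. Thus $P_Mf$ is a bounded real $\theta$-psh function, and Theorem B gives one inequality.

For the other, Section \ref{secA} shows that the dominated pairs $(\vp,V)$ with $\vp$ continuous are dense. For such a pair put $f:=\vp|_M$, so that $P_Mf\ge\vp$. By Choquet's lemma $P_Mf$ is an $L^1$ limit of $\theta$-psh functions that are at most $f$ on $M$. As in the proof of Lemma \ref{nec}, their restrictions to $M$ converge as distributions. Hence $P_Mf=\vp$ almost everywhere on $M$, and \eqref{beta} gives $\beta_v(P_Mf)\ge\beta_v(\vp)$. So $V$ is dominated by $P_Mf$.
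\end{proof}

\begin{proof}[Proof of Theorem D]
The compact group $M$ acts by translations on the compact convex set of dominated pairs, and it preserves $\|V\|(M)$. By averaging, the maximum in Theorem B is attained by an invariant current. Such a current is of the form $dd^c\Phi(y)$, where $\Phi$ is convex and even and $\Phi-Q$ is $\Gamma$-periodic. By \eqref{beta},
$$\beta_v=\frac1\pi\,h_{\partial\Phi(0)}(v)\,dx,$$
where $\partial\Phi(0)$ is the subdifferential. Since $\Phi(\gamma)-\Phi(0)=Q(\gamma)$ for $\gamma\in\Gamma$, we have $\partial\Phi(0)\subset\mathcal V$. Equality holds when $\Phi$ is the largest convex function that is at most $Q$ on $\Gamma$, and this function is admissible. As $F$ is increasing and homogeneous, the first formula follows. The second is Cauchy's formula for the perimeter.
\end{proof}

\end{document}
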